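# Is Degenerate Decoding Necessary on Bosonic Gaussian Channels?

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum decoder must recover the encoded state, but it need not identify the error that occurred. Codes that use this freedom are called degenerate, and they make quantum capacities hard to bound. Holevo and Werner (2001) computed the rate that thermal inputs achieve on phase-insensitive bosonic Gaussian channels. For the random displacement channel, this is the rate associated with identifying the error uniquely. Whether it is the capacity has remained open for channels with excess noise.

We prove that it is the capacity on an explicit open set of channels. The set contains the displacement channel with any noise variance below $(\sqrt7-1)/12\approx0.137$. It also contains every thermal attenuator of transmissivity above $3/4$ and every thermal amplifier of gain below $3/2$, each up to an explicit positive temperature. The proof builds an auxiliary decoder at the receiver that imitates any test available to the environment.

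## I. Introduction

A receiver often observes structured signals that are of no interest to it. It may decode them uniquely, or it may use their structure while tolerating ambiguity about them. For several classical random coding schemes, Saeedi Bidokhti and Prabhakaran [1] showed that the second option gains no rate. Their tool is an *auxiliary decoder*. It is assembled from unique decoders, it serves only in the proof, and it obeys essentially the error bound of the decoder it replaces. A threshold argument then turns this comparison of errors into a comparison of rates.

The same choice arises in quantum communication, where the signal of no interest is the channel error. Here non-unique (degenerate) decoding can help, as it does on very noisy qubit channels [2], [3]. We ask whether it helps on the standard models of optical and microwave links.

A phase-insensitive Gaussian channel $\mathcal N_{\kappa,m}$ multiplies the field amplitude by $\sqrt\kappa$ and adds $m$ thermal photons. It exists when $m\ge0$ and
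$$\ell:=m+1-\kappa\ge0 .$$
Let $g(x)=(x+1)\log(x+1)-x\log x$, with logarithms to base 2. Holevo and Werner [4] evaluated the coherent information of thermal inputs. At high energy it tends to
$$
I_\infty=\begin{cases}\log\dfrac1{em},&\kappa=1,\\[3mm] \log\dfrac{\kappa}{|1-\kappa|}-g\!\left(\dfrac{\min\{\ell,m\}}{|1-\kappa|}\right),&\kappa\ne1,\end{cases}\tag{1}
$$
which is therefore a lower bound on the quantum capacity $Q$. For $\kappa=1$, Harrington and Preskill [5] showed that the lattice codes of [6] achieve the rate $\log k$ for every integer $k<1/(em)$. Their decoder identifies the displacement uniquely.

The capacity is known when $\ell m=0$, since the channel is then degradable or antidegradable [7]. For $\ell,m>0$, upper bounds have been obtained from teleportation [8], from data processing and approximate degradability [9]–[11], and from degradable extensions [12]. Some approach (1) as the noise vanishes, as happens in finite dimension [13], but all leave a gap. To our knowledge, no positive value of $Q(\mathcal N_{\kappa,m})$ with $\ell,m>0$ has been determined.

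We prove that $Q(\mathcal N_{\kappa,m})=I_\infty$ whenever
$$
\big(\sqrt\ell+\sqrt m\big)^2\,\big(\kappa+6\max\{\ell,m\}\big)<\kappa^2 .\tag{2}
$$
We also determine the energy-constrained capacity under an explicit condition on the energy. The converse covers all codes, including non-Gaussian codes entangled across any number of channel uses.

*Remark 1.* We do not claim that (2) is sharp. In particular, thermal attenuators with transmissivity in $(1/2,3/4]$ are not covered. In the energy-constrained problem some condition is needed, because thermal inputs can be beaten at low energy [14].

*Remark 2.* From [1] we take the question of unique versus non-unique decoding, and our argument resembles the one there: an auxiliary decoder that covers a family of unique decoders, followed by a threshold argument. The estimates have other sources. Additivity was derived from a comparison of relative entropies by Watanabe [15], and comparing at a single input state is in the spirit of Nair's essentially less noisy order [16]. Reverse hypercontractivity was used to modify tests by Liu, van Handel and Verdú [17], and in quantum settings in [18]. Our operator estimate is a form of the concavity of the parallel sum [19]. The weighted norm in Appendix B is one of those studied in [20].

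*Remark 3.* A proof of the entropy photon-number inequality was recently announced [21]. That inequality bounds the entropy of one output of a beam splitter. Here we must bound the joint entropy of that output and the system that purifies the thermal noise, and we do not use [21].

Section II develops the method for the displacement channel. Section III applies it to attenuators and amplifiers. Two calculations are deferred to the appendices.

## II. Why the Unique Decoding Rate Is Optimal for the Displacement Channel

Let $a$ be the annihilation operator of a mode, $U(\xi)=\exp(\xi a^\dagger-\bar\xi a)$ the displacement operator, and $|z\rangle=U(z)|0\rangle$ a coherent state. We use the same symbols for $n$ modes, with $z\in\mathbb C^n$ and $\langle\xi,z\rangle=\sum_i\bar\xi_iz_i$. The vector $U(\xi)|z\rangle$ equals $|z+\xi\rangle$ up to a phase.

We write $W_v$ for a vector of independent centered circular complex Gaussians of variance $v$, and $dz$ for Lebesgue measure divided by $\pi^n$. Then
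$$
\int|z\rangle\langle z|\,dz=\mathbb 1,\qquad\int F(z)\,|\langle z|\alpha\rangle|^2dz=\mathbb E\,F(\alpha+W_1).\tag{3}
$$
The displaced thermal state is $\theta_N(\xi)=\mathbb E\,|\xi+W_N\rangle\langle\xi+W_N|$. The one-mode state $\theta_N=\theta_N(0)$ has entropy $g(N)$.

The channel $\mathcal N_{\kappa,m}$ sends $|z\rangle\langle z|$ to $\theta_m(\sqrt\kappa z)$, so
$$
\mathcal N_{\kappa',m'}\circ\mathcal N_{\kappa,m}=\mathcal N_{\kappa'\kappa,\;\kappa'm+m'}.\tag{4}
$$
The displacement channel is $\mathcal A_s=\mathcal N_{1,s}$, that is, $\mathcal A_s(\rho)=\mathbb E\,U(W_s)\rho\,U(W_s)^\dagger$. It adds variance $s$ to each quadrature, in units where the vacuum variance is $1/2$.

From now on $\mathcal N=\mathcal N_{\kappa,m}$ with $\kappa,\ell,m>0$, and $\mathcal N^c$ is a complementary channel. The coherent information of an $n$-mode state of finite energy is
$$I_c(\rho)=S(\mathcal N^{\otimes n}(\rho))-S((\mathcal N^c)^{\otimes n}(\rho)).$$
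By the coding theorem of Wilde and Qi [22], the quantum capacity with a mean of at most $N$ input photons per use is
$$
Q(\mathcal N,N)=\lim_{n\to\infty}\frac1n\sup\Big\{I_c(\rho):\ \operatorname{Tr}\rho\sum_{i=1}^na_i^\dagger a_i\le nN\Big\}.\tag{5}
$$
We put $Q(\mathcal N)=\lim_{N\to\infty}Q(\mathcal N,N)$; see also Remark 5. The lemmas below are stated for every $\kappa$ so that Section III can reuse them.

### A. What a code can gain over the thermal input

Fix $N>0$. Let $\nu_1,\nu_2$ be the positive solution of
$$
\nu_1(\nu_2+1)=\ell N,\qquad\nu_2(\nu_1+1)=m(N+1),\tag{6}
$$
and define
$$
V=\sqrt{N(N+1)\Big(1+\frac\kappa{w^2}\Big)},\qquad w=\sqrt{\ell(N+1)}+\sqrt{mN}.\tag{7}
$$

**Lemma 1.** *The channel $\mathcal N^c$ can be chosen to have two output modes and to satisfy the following, for some real $c_1,c_2$.*

1. *For all $\xi\in\mathbb C$, $\ \mathcal N^c(\theta_N(\xi))=\theta_{\nu_1}(c_1\xi)\otimes\theta_{\nu_2}(c_2\bar\xi)$.*
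2. *Any input with mean photon number $M$ gives mean photon number $\nu_j+c_j^2(M-N)$ in output mode $j$.*
3. *$\displaystyle\sum_{j=1}^2\frac{c_j^2}{\sqrt{\nu_j(\nu_j+1)}}=\frac1V$.*

The proof is in Appendix A. Write $\beta=\mathcal N(\theta_N)=\theta_{\kappa N+m}$ and $\sigma=\mathcal N^c(\theta_N)$. The thermal input gives the rate of [4],
$$
I(N)=g(\kappa N+m)-g(\nu_1)-g(\nu_2).\tag{8}
$$
By (6), $\nu_1-\nu_2=(1-\kappa)N-m$. As $N\to\infty$ there are three cases.

- If $\kappa=1$, both $\nu_j$ are asymptotic to $\sqrt{mN}$.
- If $\kappa<1$, then $\nu_1\sim(1-\kappa)N$ and $\nu_2\to m/(1-\kappa)$.
- If $\kappa>1$, then $\nu_2\sim(\kappa-1)N$ and $\nu_1\to\ell/(\kappa-1)$.

Since $g(x)=\log(ex)+o(1)$, we get $I(N)\to I_\infty$ in each case.

Now let $\rho$ be any $n$-mode state with mean total photon number $nM<\infty$. Define the relative entropies
$$
D_B(\rho)=D\big(\mathcal N^{\otimes n}(\rho)\,\|\,\beta^{\otimes n}\big),\qquad D_E(\rho)=D\big((\mathcal N^c)^{\otimes n}(\rho)\,\|\,\sigma^{\otimes n}\big).
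$$
We expand both using $-\log\theta_\nu=\log(\nu+1)+a^\dagger a\,\log(1+1/\nu)$. The receiver has $n(\kappa M+m)$ photons on average, and part 2 of Lemma 1 gives the photon numbers of the environment. All terms are finite, and
$$
I_c(\rho)=nI(N)+n\lambda(M-N)+D_E(\rho)-D_B(\rho),\tag{9}
$$
where
$$\lambda=\kappa\log\Big(1+\frac1{\kappa N+m}\Big)-\sum_jc_j^2\log\Big(1+\frac1{\nu_j}\Big)$$
depends on neither $n$ nor $\rho$.

To interpret (9), take $\kappa=1$ and $M=N$. The entropy of the environment equals the Holevo information about the displacement that is held by the output together with a purification of $\rho$. So $D_E$ is the extra ambiguity about the error that the code tolerates, and it counts as a gain. The term $D_B$ measures how well the receiver can tell the code from thermal noise, and it counts as a loss.

### B. The gain never exceeds the loss

A *test* is an operator $A$ with $0\le A\le\mathbb 1$. The argument has two steps.

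1. We replace any test that the environment uses to tell a code from noise by an auxiliary decoder at the receiver, with comparable errors of both kinds.
2. We use the threshold in Stein's lemma to conclude that $D_E\le D_B$.

The first step is the following lemma, proved in Section II-C. Its constants do not depend on $n$.

**Lemma 2.** *Let $s>0$ and suppose that*
$$
V\ge N+1+3s.\tag{10}
$$
*For every $n$, every test $A$ on $n$ copies of the environment, and every $\delta>0$, there is a projector $T$ on $n$ modes such that*
$$
\operatorname{Tr}\big[\theta_{N+s}^{\otimes n}\,T\big]\le\delta^{-2}\operatorname{Tr}\big[\sigma^{\otimes n}A\big]\tag{11}
$$
*and, for every $n$-mode state $\rho$,*
$$
\operatorname{Tr}\big[\mathcal A_s^{\otimes n}(\rho)(\mathbb 1-T)\big]\le2\delta+2\operatorname{Tr}\big[(\mathcal N^c)^{\otimes n}(\rho)(\mathbb 1-A)\big].\tag{12}
$$

The second step uses the direct part of the quantum Stein lemma [23]. If $0<R<D(\omega\|\omega')$, there are tests $A_k$ with $\operatorname{Tr}[\omega^{\otimes k}A_k]\to1$ and $\operatorname{Tr}[\omega'^{\otimes k}A_k]\le2^{-kR}$ for all large $k$.

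This finite-dimensional statement extends to bosonic modes. Apply to both states the channel
$$X\mapsto PXP+\operatorname{Tr}[(\mathbb 1-P)X]\,|0\rangle\langle0|,$$
where $P$ projects onto total photon number at most $L$. By lower semicontinuity, the relative entropy of the images exceeds $R$ for large $L$. Tests for the images pull back to tests for the original states.

**Lemma 3.** *Under (10), every $n$-mode state $\rho$ of finite energy satisfies*
$$
D_E(\rho)\le D\big(\mathcal A_s^{\otimes n}(\rho)\,\|\,\theta_{N+s}^{\otimes n}\big).\tag{13}
$$

*Proof.* Call the right side $D_s$. We may assume $D_E(\rho)>0$. Fix $0<R<D_E(\rho)$ and $0<\delta<1/2$, and take Stein tests $A_k$ for the two states that define $D_E(\rho)$.

Apply Lemma 2 to $A_k$, with $nk$ modes and input $\rho^{\otimes k}$. The resulting projector accepts $\mathcal A_s^{\otimes nk}(\rho^{\otimes k})$ with probability $p_k\ge1-2\delta-o(1)$. It accepts $\theta_{N+s}^{\otimes nk}$ with probability $q_k\le\delta^{-2}2^{-kR}$. Data processing under this binary measurement gives
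$$kD_s\ge p_k\log(1/q_k)-1.$$
Dividing by $k$ and letting $k\to\infty$, we get $D_s\ge(1-2\delta)R$. Finally let $\delta\to0$ and $R\to D_E(\rho)$. ∎

Take $\mathcal N=\mathcal A_m$ and $s=m$, and assume (10). The right side of (13) is then $D_B(\rho)$, so (9) gives
$$
I_c(\rho)\le nI(N)+n\lambda(M-N)\tag{14}
$$
for every $n$ and every $\rho$ of finite energy.

We must have $\lambda\ge0$. Otherwise, taking $\rho=\theta_M$ and $M\to\infty$ would send the right side of (14) to $-\infty$, while the left side tends to $I_\infty$. Hence $I_c(\rho)\le nI(N)$ whenever $M\le N$, with equality at $\rho=\theta_N^{\otimes n}$. By (5), $Q(\mathcal N,N)=I(N)$.

It remains to see when (10) holds at high energy. For any $\kappa$, we have $\sqrt{N(N+1)}=N+\frac12+o(1)$ and $w^2/N\to(\sqrt\ell+\sqrt m)^2$. Therefore
$$
\lim_{N\to\infty}(V-N-1)=\frac{\kappa}{2(\sqrt\ell+\sqrt m)^2}-\frac12.\tag{15}
$$
For $\kappa=1$ the limit is $\frac1{8m}-\frac12$, which exceeds $3m$ exactly when $24m^2+4m<1$. We have proved the following.

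**Theorem 1.** *If $0<m<(\sqrt7-1)/12$, then*
$$Q(\mathcal A_m)=\log\frac1{em}.$$
*Moreover, $Q(\mathcal A_m,N)=I(N)$ for all $m,N>0$ such that $V\ge N+1+3m$.*

For example, the second statement covers every $m\le0.1$ at one photon per use.

### C. Proof of Lemma 2: an auxiliary decoder

Let $O$ be the test on the input defined by
$$\operatorname{Tr}[\rho\,O]=\operatorname{Tr}[(\mathcal N^c)^{\otimes n}(\rho)A]\quad\text{for all }\rho.$$
A receiver that had identified the displacement $\xi$ uniquely could undo it and apply $O$. This gives one component decoder $U(\xi)OU(\xi)^\dagger$ for each $\xi$. The auxiliary decoder should accept what the correct component accepts, without knowing $\xi$. A union bound over the components would cost a factor exponential in $n$, so we combine them in phase space instead.

Put $t=V-N-1$, so that $t\ge3s$. Let $\mathcal D$ be the linear span of the coherent states. It is dense and invariant under displacements.

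**Claim 1.** *There is a real function $f$ on $\mathbb C^n$ such that*
$$
\mathbb E\,f(W_V)^2\le\operatorname{Tr}[\sigma^{\otimes n}A]\tag{16}
$$
*and such that $o(z)=\mathbb E\,f(z+W_t)$ satisfies*
$$
\langle\phi|O|\phi\rangle=\int o(z)\,|\langle z|\phi\rangle|^2dz\qquad\text{for all }\phi\in\mathcal D.\tag{17}
$$

The proof is in Appendix B. If $f=0$ almost everywhere, then $O=0$ and we may take $T=0$. Otherwise define
$$
u(z)=\mathbb E\,|f(z+W_t)|,\qquad h(y)=\big(\mathbb E\,f(y+W_{t-s})^2\big)^{1/2}.
$$
Both functions are positive. Both are finite, because a Gaussian density with any mean and with variance less than $V$ is bounded by a multiple of the density of $W_V$. For the same reason, (3) shows that $u$, $h$ and $h^2$ are integrable against $|\langle z|\phi\rangle|^2dz$ for every $\phi\in\mathcal D$.

*Definition of the decoder.* For $\phi\in\mathcal D$ set
$$G_0\phi=\int h(y)\,|y\rangle\langle y|\phi\rangle\,dy .$$
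By (3), the map $\phi\mapsto\langle\cdot|\phi\rangle$ is an isometry into $L^2(dy)$. The integral is understood as the adjoint of this isometry applied to $h\,\langle\cdot|\phi\rangle$. Hence
$$
\|G_0\phi\|^2\le\int h(y)^2\,|\langle y|\phi\rangle|^2dy.\tag{18}
$$
The operator $G_0$ is symmetric and nonnegative. Let $G$ be its Friedrichs extension, so that $\mathcal D$ is a core for $G^{1/2}$. The auxiliary decoder $T$ is the spectral projector of $G$ for the interval $(\delta,\infty)$.

*The decoder rarely accepts noise.* By the spectral theorem, (18) and (3),
$$\langle\alpha|T|\alpha\rangle\le\delta^{-2}\big\|G|\alpha\rangle\big\|^2\le\delta^{-2}\,\mathbb E\,h(\alpha+W_1)^2.$$
Average over $\alpha=W_{N+s}$. Since $(N+s)+1+(t-s)=V$, we obtain
$$\operatorname{Tr}[\theta_{N+s}^{\otimes n}T]\le\delta^{-2}\,\mathbb E\,f(W_V)^2 .$$
Together with (16), this proves (11).

*The decoder covers the correct component.* We use Borell's reverse hypercontractive inequality [24]. Let $Z,Z'$ be independent standard Gaussian vectors in any dimension, let $F\ge0$, and put $P_\gamma F(x)=\mathbb E\,F(\gamma x+\sqrt{1-\gamma^2}\,Z')$. For nonzero $q<p<1$ and $0\le\gamma\le\sqrt{(1-p)/(1-q)}$,
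$$\big(\mathbb E\,[P_\gamma F(Z)]^q\big)^{1/q}\ge\big(\mathbb E\,F(Z)^p\big)^{1/p}.$$
Take $F(x)=f(z+\sqrt t\,x)^2$, $p=\frac12$, $q=-\frac12$ and $\gamma^2=s/t\le\frac13$. Then $P_\gamma F(x)=h(z+\sqrt s\,x)^2$, and the inequality becomes
$$
\mathbb E\,\frac1{h(z+W_s)}\le\frac1{u(z)}\qquad\text{for every }z.\tag{19}
$$

Fix any unit vector $\psi$. By (17) and $o\le u$, every $\phi\in\mathcal D$ satisfies
$$|\langle\psi|O^{1/2}|\phi\rangle|^2\le\langle\phi|O|\phi\rangle\le\int u(z)\,|\langle z|\phi\rangle|^2dz.$$
So $\sqrt u\,\langle\cdot|\phi\rangle\mapsto\langle\psi|O^{1/2}|\phi\rangle$ is a well-defined linear functional of norm at most 1 on a subspace of $L^2(dz)$. By the Riesz theorem, there is a function $r$ with $\int|r|^2dz\le1$ and
$$
\langle\psi|O^{1/2}|\phi\rangle=\int r(z)\sqrt{u(z)}\,\langle z|\phi\rangle\,dz\qquad\text{for all }\phi\in\mathcal D.
$$
Replace $\phi$ by $U(\xi)^\dagger\phi$, and note that $|\langle z|U(\xi)^\dagger|\phi\rangle|=|\langle z+\xi|\phi\rangle|$. The Cauchy–Schwarz inequality with weight $h(z+\xi)$ gives
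$$
|\langle\psi|O^{1/2}U(\xi)^\dagger|\phi\rangle|^2\le C(\xi)\,\|G^{1/2}\phi\|^2,\qquad C(\xi)=\int\frac{|r(z)|^2\,u(z)}{h(z+\xi)}\,dz.\tag{20}
$$
By (19) and Tonelli's theorem, $\mathbb E\,C(W_s)\le1$. In particular, $C(\xi)$ is finite for almost every $\xi$.

For such $\xi$, inequality (20) extends from the core $\mathcal D$ to the whole domain of $G^{1/2}$. That domain contains
$$\phi=(\mathbb 1-T)U(\xi)O^{1/2}\psi,$$
and this vector satisfies $\|G^{1/2}\phi\|^2\le\delta\|\phi\|^2$. For it, the left side of (20) equals $\|\phi\|^4$. Thus $\|\phi\|^2\le\delta\,C(\xi)$, and
$$
\mathbb E\,\big\|(\mathbb 1-T)U(W_s)O^{1/2}\psi\big\|^2\le\delta.\tag{21}
$$

*The total error.* Split $\psi=O^{1/2}\psi+(\mathbb 1-O^{1/2})\psi$. The first part is what the correct component accepts, and (21) controls it. The second part is controlled by the error of the environment's own test, since $(1-\sqrt x)^2\le1-x$ on $[0,1]$. Therefore
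$$
\mathbb E\,\big\|(\mathbb 1-T)U(W_s)\psi\big\|^2\le2\delta+2\langle\psi|(\mathbb 1-O)|\psi\rangle .
$$
This is (12) for pure states. The projector $T$ does not depend on $\psi$, so (12) follows for all states by linearity. ∎

### D. Discussion

*Remark 4.* The map $A\mapsto T$ is nonlinear and acts on all $n$ modes at once. It does not come from a channel that simulates the environment, so the argument needs no degradability.

*Remark 5.* Removing the energy constraint altogether gives the same capacity. Letting $N\to\infty$ above shows that $I_c(\rho)\le nI_\infty$ for every state of finite energy, however large that energy is. In an unconstrained entanglement generation code, the joint state of reference and input may be taken pure, because fidelity is linear in it. It may then be truncated in photon number with arbitrarily small loss of fidelity. The usual weak converse applies, since its continuity term depends only on the dimension of the reference.

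## III. More Examples

The assumption $\kappa=1$ served only to bound the right side of (13) by $D_B$. For other channels, the receiver first restores unit gain. Set
$$s=\frac{\max\{\ell,m\}}\kappa .$$
If $\kappa<1$, we follow $\mathcal N$ by the amplifier $\mathcal N_{1/\kappa,\,1/\kappa-1}$. If $\kappa>1$, we follow it by the attenuator $\mathcal N_{1/\kappa,\,0}$. By (4), the composition is $\mathcal A_s$ in both cases, and the second channel maps $\beta$ to $\theta_{N+s}$. Data processing gives
$$D\big(\mathcal A_s^{\otimes n}(\rho)\,\|\,\theta_{N+s}^{\otimes n}\big)\le D_B(\rho).$$

Under (10), Lemma 3 therefore yields $D_E\le D_B$. Inequality (14) and the paragraph after it apply unchanged. By (15), condition (10) holds for all large $N$ if
$$\frac{\kappa}{2(\sqrt\ell+\sqrt m)^2}-\frac12>\frac{3\max\{\ell,m\}}\kappa,$$
and this is (2). We obtain the general result.

**Theorem 2.** *Let $\kappa>0$, $m>0$ and $\ell=m+1-\kappa>0$.*

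1. *If $N>0$ and $V\ge N+1+3\max\{\ell,m\}/\kappa$, with $V$ as in (7), then $Q(\mathcal N_{\kappa,m},N)=I(N)$.*
2. *If (2) holds, then $Q(\mathcal N_{\kappa,m})=I_\infty$.*

### A. Thermal attenuator

This channel mixes the input with a thermal mode of $N_e>0$ photons on a beam splitter of transmissivity $\eta$. Here $\kappa=\eta$, $m=(1-\eta)N_e$ and $\ell=(1-\eta)(N_e+1)$. Theorem 2 gives
$$Q=\log\frac\eta{1-\eta}-g(N_e)$$
whenever
$$
(1-\eta)\big(\sqrt{N_e+1}+\sqrt{N_e}\big)^2\big(\eta+6(1-\eta)(N_e+1)\big)<\eta^2.\tag{22}
$$
At $N_e=0$, condition (22) reads $\eta>3/4$. Every such $\eta$ is therefore covered up to a positive temperature. For instance, (22) holds for $N_e\le0.049$ at $\eta=0.8$, for $N_e\le0.63$ at $\eta=0.9$, and for $N_e\le12$ at $\eta=0.99$.

### B. Thermal amplifier

An amplifier of gain $\kappa>1$ whose idler carries $N_e>0$ thermal photons has $m=(\kappa-1)(N_e+1)$ and $\ell=(\kappa-1)N_e$. Theorem 2 gives
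$$Q=\log\frac\kappa{\kappa-1}-g(N_e)$$
whenever
$$(\kappa-1)\big(\sqrt{N_e+1}+\sqrt{N_e}\big)^2\big(\kappa+6(\kappa-1)(N_e+1)\big)<\kappa^2 .$$
At $N_e=0$ this reads $\kappa<3/2$. At $\kappa=1.1$ it holds for $N_e\le0.85$.

### C. Private communication over the thermal attenuator

Using displaced thermal states, Sharma, Wilde, Adhikari and Takeoka [9] showed that the private capacity $P$ of a thermal attenuator is at least $I(N)-I(N_0)$ for all $0<N_0<N$.

As $N_0\to0$, equations (6) give $\nu_1\sim\ell N_0/(m+1)$ and $\nu_2=m+O(N_0)$. Since $m>0$, it follows from (8) that $I(N_0)=-g(\nu_1)+O(N_0)$. This is negative for small $N_0$, because $g(x)/x\to\infty$ as $x\to0$. Letting $N\to\infty$ gives $P>I_\infty$. With Theorem 2, this gap between two lower bounds becomes a gap between capacities.

**Corollary 1.** *Every thermal attenuator with $N_e>0$ that satisfies (22) has $P>Q$.*

For these channels, no upper bound that also bounds the private capacity can equal $Q$. This includes the bounds from teleportation and from degradable extensions.

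## IV. Conclusion

We determined the quantum capacity of the phase-insensitive Gaussian channels that satisfy (2). For these channels, whatever a code gains by leaving the error ambiguous is offset by structure that the receiver can detect, so the Holevo–Werner rate cannot be improved. The exact boundary of the region where this rate is optimal remains open. In particular, we do not know whether the region contains every transmissivity above $1/2$ at sufficiently low temperature.

## Appendix A: Proof of Lemma 1

Let $\tau=\kappa/(m+1)$, which lies in $(0,1)$ because $\ell>0$. By (4), $\mathcal N$ is a pure-loss channel of transmissivity $\tau$ followed by a quantum-limited amplifier of gain $m+1$. With vacuum ancillas $v_1,v_2$ and $a'=\sqrt\tau\,a+\sqrt{1-\tau}\,v_1$, the environment modes are
$$e_1=\sqrt{1-\tau}\,a-\sqrt\tau\,v_1,\qquad e_2=\sqrt m\,a'^\dagger+\sqrt{m+1}\,v_2 .$$
For the input $\theta_M$ they are in a centered Gaussian state with
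$$x_1=\langle e_1^\dagger e_1\rangle=(1-\tau)M,\qquad x_2=\langle e_2^\dagger e_2\rangle=m(\tau M+1),$$
$$y=\langle e_1e_2\rangle=\sqrt{m\tau(1-\tau)}\,M,\qquad\langle e_j^2\rangle=\langle e_1^\dagger e_2\rangle=0.$$
Substitution gives
$$
x_1(x_2+1)-y^2=\ell M,\qquad x_2(x_1+1)-y^2=m(M+1).\tag{23}
$$

Consider the two-mode squeezer
$$b_1=e_1\cosh\zeta-e_2^\dagger\sinh\zeta,\qquad b_2=e_2\cosh\zeta-e_1^\dagger\sinh\zeta .$$
It preserves this form of the moments. It also preserves $x_1-x_2$ and $(x_1+x_2+1)^2-4y^2$, and hence both left sides of (23).

Choose $\tanh2\zeta=2y/(x_1+x_2+1)$, evaluated at $M=N$. The ratio is less than 1 by (23). Take $b_1,b_2$ as the outputs of $\mathcal N^c$. At $M=N$ they are uncorrelated, so their state is a product of thermal states. By (23), its photon numbers solve (6).

Up to terms linear in the ancillas, $b_1=c_1a$ and $b_2=c_2a^\dagger$ with $c_1,c_2$ real. The ancillas are centered and independent of the input. Parts 1 and 2 follow.

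For part 3, note that under the input $\theta_M$ the modes $b_j$ have $x_j=\nu_j+c_j^2(M-N)$ and $y=c_1c_2(M-N)$. Differentiating (23) at $M=N$ gives
$$c_1^2(\nu_2+1)+c_2^2\nu_1=\ell,\qquad c_1^2\nu_2+c_2^2(\nu_1+1)=m.$$
This linear system has determinant $\nu_1+\nu_2+1>0$. By (6), the derivatives $d\nu_j/dN$ solve the same system, so $c_j^2=d\nu_j/dN$. The sum in part 3 is therefore $2\,d\Sigma/dN$, where
$$\Sigma=\operatorname{arsinh}\sqrt{\nu_1}+\operatorname{arsinh}\sqrt{\nu_2}.$$
The addition formula and (6) give $\sinh\Sigma=\sqrt{\ell N}+\sqrt{m(N+1)}$. Consequently
$$2\,\frac{d}{dN}\sinh\Sigma=\frac w{\sqrt{N(N+1)}},\qquad\cosh^2\Sigma=1+w^2+m-\ell=w^2+\kappa .$$
Dividing the first expression by $\cosh\Sigma$ gives $2\,d\Sigma/dN=1/V$. ∎

## Appendix B: Every Test of the Environment Has a Square-Integrable Symbol (Claim 1)

*One mode.* For $\nu>0$ put
$$y=\sqrt{\frac\nu{\nu+1}},\qquad\nu'=\frac y{1-y},\qquad J=\frac{1-y^2}y=\frac1{\sqrt{\nu(\nu+1)}},$$
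and define the positive trace-class operator
$$K_\nu(\xi)=\sqrt{\frac{1+y}{1-y}}\;e^{J|\xi|^2}\;\theta_{\nu'}\!\Big(\frac{1+y}{\sqrt y}\,\xi\Big).$$
We use the standard formulas
$$\langle z|\theta_\nu(\xi)|z\rangle=\frac{e^{-|z-\xi|^2/(\nu+1)}}{\nu+1},\qquad\operatorname{Tr}[\theta_\nu(\xi)\theta_\nu(\xi')]=\frac{e^{-|\xi-\xi'|^2/(2\nu+1)}}{2\nu+1},$$
$$\theta_\nu^{1/4}|z\rangle=(1-y^2)^{1/4}\,e^{-(1-y)|z|^2/2}\,|\sqrt y\,z\rangle .$$
The first and third give
$$\langle z|\theta_\nu^{1/4}K_\nu(\xi)\theta_\nu^{1/4}|z\rangle=(1-y^2)\,e^{-(1-y^2)|z-\xi|^2}=\langle z|\theta_\nu(\xi)|z\rangle .$$
A bounded operator is determined by its expectations in coherent states. Using also the second formula, with $2\nu'+1=(1+y)/(1-y)$, we obtain
$$
\theta_\nu^{1/4}K_\nu(\xi)\theta_\nu^{1/4}=\theta_\nu(\xi),\qquad\operatorname{Tr}[K_\nu(\xi)K_\nu(\xi')]=e^{2J\operatorname{Re}(\bar\xi\xi')}.\tag{24}
$$

*Construction of $f$.* For $\xi\in\mathbb C^n$ let
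$$K_\xi=\bigotimes_{i=1}^nK_{\nu_1}(c_1\xi_i)\otimes K_{\nu_2}(c_2\bar\xi_i),\qquad L_\xi(x)=\exp\frac{2\operatorname{Re}\langle\xi,x\rangle-|\xi|^2}V .$$
The function $L_\xi$ is the density of the law of $\xi+W_V$ with respect to the law of $W_V$. By (24) and part 3 of Lemma 1, the two families have the same Gram matrix:
$$
\operatorname{Tr}[K_\xi K_{\xi'}]=e^{2\operatorname{Re}\langle\xi,\xi'\rangle/V}=\mathbb E\,[L_\xi(W_V)L_{\xi'}(W_V)].\tag{25}
$$

Let $\tilde A=(\sigma^{\otimes n})^{1/4}A\,(\sigma^{\otimes n})^{1/4}$. Since $0\le A\le\mathbb 1$,
$$\operatorname{Tr}\tilde A^2=\operatorname{Tr}\big[(\sigma^{\otimes n})^{1/2}A\,(\sigma^{\otimes n})^{1/2}A\big]\le\operatorname{Tr}[\sigma^{\otimes n}A].$$
By (25) and the Cauchy–Schwarz inequality, $L_\xi\mapsto\operatorname{Tr}[K_\xi\tilde A]$ extends to a linear functional on the real span of the $L_\xi$. Its squared norm, with respect to $L^2$ of the law of $W_V$, is at most $\operatorname{Tr}\tilde A^2$. Let $f$ represent this functional. Then (16) holds. By (24) and part 1 of Lemma 1,
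$$
\mathbb E\,f(\xi+W_V)=\operatorname{Tr}[K_\xi\tilde A]=\operatorname{Tr}[\theta_N(\xi)\,O]\qquad\text{for all }\xi\in\mathbb C^n.\tag{26}
$$

*Identification of $O$.* Put
$$\Delta(\alpha)=\mathbb E\,f(\alpha+W_{1+t})-\langle\alpha|O|\alpha\rangle .$$
Since $V=N+1+t$, Jensen's inequality shows that $\Delta$ is square integrable under the law of $W_N$. Equation (26) says that $\mathbb E\,\Delta(\xi+W_N)=0$ for all $\xi$. So $\Delta$ is orthogonal to every exponential $e^{2\operatorname{Re}\langle\xi,\cdot\rangle/N}$. These exponentials span a dense subspace of the Gaussian $L^2$ space, and hence $\Delta=0$ almost everywhere.

Next, $\mathbb E\,|o(W_{N+1})|\le\mathbb E\,|f(W_V)|<\infty$. As $N>0$, it follows that $\int|o(z)|\,e^{-|z|^2+c|z|}dz<\infty$ for every $c$. The function
$$\Gamma(\alpha',\alpha)=\int o(z)\,e^{-|z|^2+\langle\alpha',z\rangle+\langle z,\alpha\rangle}dz-e^{(|\alpha'|^2+|\alpha|^2)/2}\langle\alpha'|O|\alpha\rangle$$
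is therefore entire in $(\bar\alpha',\alpha)$. By (3), $\Gamma(\alpha,\alpha)=e^{|\alpha|^2}\Delta(\alpha)$. This vanishes almost everywhere, and so everywhere by continuity.

An entire function of $(\bar\alpha',\alpha)$ that vanishes whenever $\alpha'=\alpha$ is identically zero. Thus
$$\langle\alpha'|O|\alpha\rangle=\int o(z)\,\langle\alpha'|z\rangle\langle z|\alpha\rangle\,dz$$
for all $\alpha,\alpha'$, and (17) follows by sesquilinearity. ∎
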